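# The Lorentz Gas of the Pinwheel Tiling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a small reflecting disk is placed in each tile of a pinwheel tiling, then a particle moving among the disks obeys the linear Boltzmann equation in the Boltzmann–Grad limit. To our knowledge this is the first derivation of that equation from an explicit, nonrandom configuration of scatterers. It rests on a second result, that pinwheel subdivision makes suitably aligned tilings coalesce.

&nbsp;

A Lorentz gas in the plane consists of a point particle which moves at unit speed and is reflected specularly by disks of radius $r$, centered at the points of a fixed set $P$ of density 1. The mean free path is of order $1/r$. In the Boltzmann–Grad limit one measures length and time in this unit and lets $r\to0$. Treating successive collisions as independent, Lorentz [11] argued that the density of the particle in phase space should then satisfy the linear Boltzmann equation. With the plane identified with $\mathbb C$, it reads
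$$(\partial_t+v\cdot\nabla_x)f(t,x,v)=\int_{-1}^{1}\big[f(t,x,-ve^{2i\arcsin b})-f(t,x,v)\big]\,db.\tag1$$

Whether this is correct depends on $P$. Three kinds of configuration are understood.

(i) *Random sets.* Equation (1) was derived by Gallavotti [6] for Poisson scatterers, by Spohn [20] for more general ensembles, and by Boldrighini, Bunimovich and Sinai [2] for almost every Poisson sample. It also holds for certain randomized lattices [18].

(ii) *Lattices.* Free paths have heavy tails [3], equation (1) is false [7], and a kinetic equation with additional variables takes its place [12].

(iii) *Incommensurate unions of lattices, and cut-and-project quasicrystals.* The limit is again governed by a space of lattices, and the kinetic equation again has additional variables [13, 14, 15].

So the known derivations of (1) put randomness into the medium, while the ordered media that have been analyzed behave differently. This leaves the problem of deriving Lorentz's equation for some explicit deterministic medium. We solve it with the pinwheel tilings of Conway and Radin, which come from a single inflation rule and can even be enforced by matching rules [16, 17].

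For $a\in\mathbb C$, $u\neq0$ and $\epsilon=\pm1$, let $[a,u,\epsilon]$ be the triangle with vertices $a$, $a+2u$ and $a+(2+\epsilon i)u$. Its "size" is $|u|$, its "hand" is $\epsilon$, and its "grid" is $a+u\mathbb Z[i]$. With $w=u/(2-\epsilon i)$, the pinwheel rule cuts it into five children, numbered 1 to 5:
$$[a,w,-\epsilon],\quad[a+u,w,-\epsilon],\quad[a+2u,\epsilon iw,-\epsilon],\quad[a+4w,-w,\epsilon],\quad[a+u,w,\epsilon].\tag2$$
A triangle of size $5^{l/2}$ has "level" $l$. A tile is a triangle of level 0, and has area 1. A pinwheel tiling is a tiling of the plane in which any finitely many tiles are descendants of one triangle.

Put $\alpha=\arg(2+i)$ and $\rho=e^{2i\alpha}=(2+i)/(2-i)$. Since $\rho$ is not an algebraic integer, $\alpha/\pi$ is irrational. The five children share a grid, which contains that of their parent; the resulting lattice structure was noticed in [1]. Suppose $z$ is uniformly distributed in a triangle with grid $e^{i\alpha X_0}\mathbb Z[i]$, and let $\epsilon_t$ be the hand of the descendant of depth $t$ containing $z$. That descendant has grid
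$$5^{-t/2}e^{i\alpha X_t}\mathbb Z[i],\qquad\text{where } X_{t+1}=X_t+\epsilon_t.\tag3$$
We call $X_t$ its "index". The hands form a Markov chain which changes sign with probability $3/5$.

Our starting point is Radin's idea [16] of carrying the rotation angle through the inflation by twisting the substitution matrix. For the pinwheel, with angles taken modulo $\pi/2$ as in [9], the twisted matrix is
$$\begin{pmatrix}2e^{i\theta}&3e^{-i\theta}\\3e^{i\theta}&2e^{-i\theta}\end{pmatrix},$$
and its powers give the characteristic function of the walk (3). Radin used such matrices to show that orientations become uniformly distributed. We follow the same walk in several hierarchies at once. Walks attached to distant points are usually independent in the limit, whereas walks attached to the same point merge. The second fact makes a large piece of the tiling nearly a patchwork of periodic patterns. The first makes the choice of pattern look random at the few places where the particle tests it.

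The precise setting is as follows.

- An interior point of $[0,1,+]$ is fixed, and $P$ consists of the corresponding points in the tiles of a pinwheel tiling.
- The initial position $q$ and velocity $v$ are such that $(rq,v)$ has a fixed probability density $f_0$ on $\mathbb R^2\times S^1$. We ignore starts inside a disk, whose probability tends to 0.
- The $j$th free flight has length $\xi_j/r$, and the center of the disk which ends it is at signed distance $rb_j$ from the line of flight.

**Theorem 1.** *For every pinwheel tiling, every $f_0$ and every $k$, the law of $(rq,v,\xi_1,b_1,\dots,\xi_k,b_k)$ converges weakly as $r\to0$ to*
$$f_0(x,v)\,dx\,dv\prod_{j=1}^k e^{-2\xi_j}\,d\xi_j\,db_j\qquad(\xi_j>0,\ |b_j|<1).$$
*Consequently, for each $t\ge0$ the law of $(rq(t/r),v(t/r))$ converges weakly to the mild solution of* (1) *with initial value $f_0$.*

**Theorem 2.** *For each $\eta>0$ there are $\delta>0$ and $N_0$ with the following property. Let a square $Q$ of side at least 1 be covered by two tilings, all of whose tiles have grids $e^{i\alpha X}\mathbb Z[i]$ with $X$ even. Suppose that $N\ge N_0$ and that the absolute difference of their indices has mean at most $\delta\sqrt N$ over $Q$. Then after $N$ subdivisions the two tilings have the same triangle at all points of $Q$ outside a set of area $\eta|Q|$.*

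The proofs use the exponential large deviation bound for finite mixing Markov chains, and two standard facts about martingales. First, if martingale differences $d_0,\dots,d_{N-1}$ have uniformly bounded fourth moments, and the average of their conditional variances tends in probability to a constant $\sigma^2$, then $N^{-1/2}\sum d_t$ is asymptotically normal with variance $\sigma^2$ [10, Corollary 3.1]. Second, a martingale with $W_0=0$ satisfies Burkholder's inequality [4]:
$$\mathbb P\Big(\sum_{t<N}(W_{t+1}-W_t)^2>s^2\Big)\le C\,\mathbb E|W_N|/s.\tag4$$

We begin with $k$ arbitrary tilings by triangles of size 1, each covering a square $Q$ of side at least 1. Let $z$ be uniform in $Q$. Let $T^j_t$ be the triangle containing $z$ in the $t$th subdivision of the $j$th tiling, and $\epsilon^j_t$ its hand. Let $\mathcal G_t$ be generated by $T^1_t,\dots,T^k_t$. We obtain martingales for this joint filtration by Gordin's device [8].

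**Lemma 1.** *The sums $g^j_t=\sum_{h\ge0}\mathbb E[\epsilon^j_{t+h}\mid\mathcal G_t]$ converge geometrically in $L^4$, with bounds depending only on $k$. The process $\sum_{s<t}\epsilon^j_s+g^j_t$ is a martingale.*

*Proof.* Let $h'=\lfloor h/2\rfloor$, and consider the triangles of depth $t+h'$ in the $j$th tiling. On each of them $\epsilon^j_{t+h}$ has mean $\pm5^{h'-h}$. Those not contained in one atom of $\mathcal G_t$ lie within $C5^{-(t+h')/2}$ of $\partial Q$ or of an edge of depth $t$, so they cover a proportion at most $Ck5^{-h'/2}$ of $Q$. Hence $\mathbb E[\epsilon^j_{t+h}\mid\mathcal G_t]$ has $L^1$ norm at most $Ck5^{-h/4}$. It is also bounded by 1, which gives the $L^4$ estimate. Finally $\mathbb E[g^j_{t+1}\mid\mathcal G_t]=g^j_t-\epsilon^j_t$. ∎

To measure the resemblance of two sequences of hands, put
$$c^{ij}_h=\frac1N\sum_{0\le t<N-h}\epsilon^i_t\epsilon^j_{t+h},\qquad c^{ij}=\sum_{h\ge0}2^{-h}\big(|c^{ij}_h|+|c^{ji}_h|\big).$$

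**Lemma 2.** *Let $N\to\infty$ with $k$ fixed, the square and the tilings being allowed to vary. If $\mathbb Ec^{ij}\to0$ for all $i\ne j$, then the variables $N^{-1/2}\sum_{t<N}\epsilon^j_t$ converge jointly to independent centered normal variables of variance $2/3$.*

*Proof.* With $G^j_t=g^j_t-\epsilon^j_t$, the martingale differences are $d^j_t=g^j_{t+1}-G^j_t$, and
$$\mathbb E[d^i_td^j_t\mid\mathcal G_t]=\mathbb E[g^i_{t+1}g^j_{t+1}\mid\mathcal G_t]-G^i_tG^j_t.$$
Average over $t<N$. By orthogonality, dropping the conditional expectation on the right costs $O(N^{-1/2})$ in $L^2$. After a shift of index we are left with the average of
$$g^i_tg^j_t-G^i_tG^j_t=\epsilon^i_t\epsilon^j_t+\sum_{h\ge1}\mathbb E[\epsilon^i_t\epsilon^j_{t+h}+\epsilon^j_t\epsilon^i_{t+h}\mid\mathcal G_t].$$
The tail of this series is uniformly small by Lemma 1. For fixed $h$ the conditional expectation can again be dropped from the average, because errors at times $h$ or more apart are orthogonal. This leaves $c^{ij}_h+c^{ji}_h$.

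For $i\neq j$ these terms tend to 0. For $i=j$, the law of the hands is at most a constant times that of the Markov chain, since the tiles meeting $Q$ have area at most $C|Q|$. So $c^{jj}_h\to(-1/5)^h$ in probability, and $1+2\sum_{h\ge1}(-1/5)^h=2/3$. Now apply the martingale central limit theorem to linear combinations. ∎

Next take two tilings as in Theorem 2, and distinguish the second by a prime. The integer $\Delta_t=(X_t-X'_t)/2$ changes by at most 1 at each step. By Lemma 1 there is a martingale $Z_t=\Delta_t+g_t$ with $g_t$ bounded in $L^4$.

Any triangle $[a,u,\epsilon]$ is half of a rectangle. Translating the bisected rectangle by $2u\mathbb Z+iu\mathbb Z$ gives a "brick tiling", whose triangles all have the same grid and hand. It is invariant under $2u\mathbb Z[i]$, and each grid carries eight brick tilings. Also, $2+i$ and $2-i$ are coprime. So if $G$ is a square lattice and $G'=\rho^{\pm D}G$, then $G+G'$ and $G\cap G'$ are square lattices with
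$$\operatorname{mesh}(G+G')=5^{-D/2}\operatorname{mesh}G,\qquad\operatorname{mesh}(G\cap G')=5^{D/2}\operatorname{mesh}G.\tag5$$

**Lemma 3.** *For each $\eta>0$ there is $D_0$ with the following property. Let $N\to\infty$ through any sequence of squares and pairs of tilings with $\mathbb E|\Delta_0|=o(\sqrt N)$. Let $\sigma$ be either $0$ or a stopping time with $|\Delta_\sigma|=1$ on $\{\sigma<\infty\}$. Let $\tau$ be the first time $t\ge\sigma$ with $\Delta_t=0$. Then*
$$\limsup\frac1N\,\mathbb E\,\#\{t<N:\ \sigma\le t<\tau,\ |\Delta_t|\ge D_0\}\le\eta.$$

*Proof.* We show that $\Delta$ fluctuates little between $\sigma$ and $\tau$, and then that it must fluctuate whenever it is large.

For $t\le2N$, the martingale $W_t=\operatorname{sgn}(\Delta_\sigma)(Z_{t\wedge\tau}-Z_{t\wedge\sigma})$ has mean zero and is bounded below by $-1-|\Delta_0|-2\max_{s\le2N}|g_s|$. The maximum has mean $O(N^{1/4})$, so $\mathbb E|W_{2N}|=o(\sqrt N)$. By (4), $N^{-1}\sum_{t<2N}(W_{t+1}-W_t)^2$ tends to 0 in probability. It is bounded in $L^2$, so it tends to 0 in mean.

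Fix $m$ and put $Y_s=(\Delta_{s+m}-\Delta_s)^2$. When $\sigma\le s\le(\tau\wedge2N)-m$ we have
$$Y_s\le3m\sum_{t=s}^{s+m-1}(W_{t+1}-W_t)^2+3g_s^2+3g_{s+m}^2.$$
Summing over these $s$,
$$\mathbb E\sum_sY_s\le C_0N+o(N),\qquad C_0\text{ independent of }m.\tag6$$

Call $t$ "dull" if the average of $Y_s$ over $t\le s<t+\lfloor|\Delta_t|/2\rfloor$ is less than $m/10$. We claim that, with constants depending only on $m$,
$$\mathbb P(|\Delta_t|=D,\ t\text{ dull})\le CDe^{-cD}\qquad\text{for }4m\le D\le t.\tag7$$
Cut $Q$ into squares of side comparable to $5^{(D-t)/2}$. Each meets a bounded number of triangles of depth $t-D$, so $X_t$ takes $O(D)$ values on it. On such a square, therefore, the triangles $T_t,T'_t$ with $|\Delta_t|=D$ belong to one of $O(D)$ pairs of brick tilings. Fix one pair, with grids $G$ and $G'$. By (5), at the cost of a constant factor we may take $z$ uniform modulo $2(G\cap G')$.

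Let $w$ be independent of $z$ and uniform in a fundamental square of $2(G+G')$. Then $z$ modulo $2G$ and $z+w$ modulo $2G'$ are independent and uniform, as one sees by integrating characters. They generate two independent Markov chains of hands. Dullness involves at most $3D/4$ further subdivisions, and $|w|\le C5^{-(t+D)/2}$. So replacing $z$ by $z+w$ in the second tiling matters with probability at most $C5^{-D/8}$. For independent stationary chains,
$$\mathbb EY_s=\tfrac12\Big(m+2\sum_{0<h<m}(m-h)(-1/5)^h\Big)\ge3m/10.$$
The large deviation bound now gives (7).

Since $\mathbb E|\Delta_t|\le o(\sqrt N)+C\sqrt t$, the expected number of $t<N$ with $|\Delta_t|>t$ is $o(N)$. Take $D_0\ge4m$, and consider the times counted in the lemma which are not dull and satisfy $|\Delta_t|\le t$. Proceeding from the left, cover them by disjoint intervals $[t,t+\lfloor|\Delta_t|/2\rfloor)$, each starting at such a time. These intervals lie in the range of summation of (6), so their total length is at most $(10/m)\sum_sY_s$. The limit superior in the lemma is thus at most
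$$10C_0/m+\sum_{D\ge D_0}CDe^{-cD}.$$
Choose $m$ and then $D_0$. ∎

Call two triangles $[a,u,\epsilon]$ and $[a',u',\epsilon']$ an "overlap" if their interiors meet, their grids have a common point, and $u/u'\in\rho^\Delta\{\pm1,\pm i\}$ for an integer $\Delta$. Descendants of equal depth whose interiors meet again form an overlap. The next statement is the analogue, in the presence of rotations, of Solomyak's overlap coincidence condition [19].

**Lemma 4.** *The two triangles of any overlap have a common descendant.*

*Proof.* We first find a descendant overlap with $\Delta=0$. Say that an overlap is "$s$ apart" if it and all its descendant overlaps have $\Delta\ge s$. If $\Delta=0$ cannot be reached, then after interchanging the triangles if necessary we have an overlap $(T,T')$ which is 1 apart. Some descendant of $T$ of hand $+$ lies inside $T'$, and is covered by triangles from which it is 1 apart. By similarity, every triangle of hand $+$ has such a cover.

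Given an overlap which is $s$ apart, $s\ge1$, pass to a descendant overlap $(S,S')$ in which $S'$ has hand $+$. Choose $S''$ so that $(S',S'')$ is 1 apart and the three interiors meet. Normalize the grid of $S'$ to be $\mathbb Z[i]$. The grids of $S$ and $S''$ meet it in residue classes modulo a power of $2+i$ and a power of $2-i$ respectively. By the Chinese remainder theorem the three grids have a common point. Small descendants of $S$ and $S''$ inside the triple intersection then form an overlap which is $s+1$ apart.

So some overlap is $D_0$ apart, where $D_0$ is given by Lemma 3 for $\eta=1/2$. Take a square inside it, subdivide until the triangles are smaller than the square, and rescale. Lemma 3 with $\sigma=0$ gives a contradiction.

It remains to treat two triangles with the same grid. The legs of a triangle consist of three edges of its grid, which are the hypotenuses of children 1, 2 and 3. Say that two triangles are "flush" if they have such an edge in common and lie on the same side of it. Flush triangles of equal hand have a common child. Flush triangles of opposite hand have children which, after a similarity, are $[0,2+i,-]$ and its mirror image in the line $\operatorname{Re}z=5/2$. These have the children $[0,1,+]$ and $[1,1,+]$, which are flush and of equal hand. So flush triangles always have a common descendant.

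A triangle meets two squares of its grid. One piece has relative area $1/4$ and contains one side of its square; the other has relative area $3/4$ and contains two adjacent sides. Consider an overlap which is not flush, and a square in which the interiors meet. Up to similarity and interchange, there are two cases in which both pieces are small, three in which one is small, and two in which both are large. In each we may take $T=[0,1,+]$, with $T'$ as in the table. The words specify descendants $S$ of $T$ and $S'$ of $T'$ by successive use of (2), read from the left. The factor $\beta$ clears denominators.

| $T'$ | words | $\beta$ | $\beta S$ | $\beta S'$ |
|---|---|---|---|---|
| $[i,-i,+]$ | 1; 4 | $2-i$ | $[0,1,-]$ | $[1-2i,i,+]$ |
| $[1+i,-i,-]$ | 12; 12 | $5$ | $[2+i,1,+]$ | $[4+3i,-i,-]$ |
| $[1-i,i,+]$ | 1; 5 | $2-i$ | $[0,1,-]$ | $[2-i,i,+]$ |
| $[-1+i,1,-]$ | 12; 32 | $5$ | $[2+i,1,+]$ | $[4+3i,-i,-]$ |
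| $[-i,i,-]$ | 142; 424 | $10+5i$ | $[6+3i,-1,+]$ | $[5+i,i,+]$ |
| $[3+i,-1,+]$ | 5; 4 | $2-i$ | $[2-i,1,+]$ | $[3-i,1,+]$ |
| $[1-i,i,-]$ | 32; 32 | $5$ | $[9+2i,i,+]$ | $[7+4i,1,-]$ |

In every row $S$ and $S'$ are flush. ∎

*Proof of Theorem 2.* It suffices to show that $\mathbb P(T_N\ne T'_N)\to0$ along any sequence with $N\to\infty$ and $\mathbb E|\Delta_0|=o(\sqrt N)$.

Up to similarity there are finitely many overlaps with $|\Delta|\le D$. By Lemma 4 there are $h$ and $p>0$, depending on $D$, such that $\mathbb P(T_{t+h}=T'_{t+h}\mid\mathcal G_t)\ge p$ whenever $|\Delta_t|\le D$ and $T_t\subset Q$. Once equal, the triangles stay equal, and $\mathbb P(T_t\not\subset Q)\le C5^{-t/2}$. Therefore
$$\mathbb E\,\#\{t:\ |\Delta_t|\le D,\ T_t\ne T'_t\}\le h/p+C.\tag8$$

Let $\eta>0$. By (8) with $D=0$, there is $J$ such that $\Delta$ leaves zero more than $J$ times with probability at most $\eta$. Apply Lemma 3, with $\eta/(J+1)$, at time 0 and at each of the first $J$ departures. Apply (8) with the resulting $D_0$. The expected proportion of $t<N$ with $T_t\ne T'_t$ is then at most $2\eta+o(1)$. This proportion is 1 when $T_N\ne T'_N$. ∎

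We turn to Theorem 1. By approximation in $L^1$ we may assume that $f_0$ is continuous with compact support. Put $R=1/r$ and fix $t_0$. Choose $\Lambda\ge1$ so that all trajectories, up to time $(t_0+1)R$, stay in the disk $B$ of radius $\Lambda R$ about the origin. Fix $c_0\le1$ so that the marked points of any two tiles with disjoint interiors are at least $c_0$ apart, and call a set "separated" if its points are at least $c_0$ apart. From now on $C$ may depend on these data, but not on $r$ or on the parameters $\kappa$ and $\eta$ below. The notation $o(\cdot)$ refers to $r\to0$ with those parameters fixed.

**Lemma 5.** *Let $0<\kappa<1/2$. There is a finite set of labels $\lambda$, with probabilities $p_\lambda>0$ independent of $r$, such that for small $r$ one can find:*

- *a square lattice $\Gamma$ of mesh $o(R)$, whose fundamental squares we call "cells";*
- *a $\Gamma$-periodic set $P_\lambda$ for each label, and a label $\lambda(Q)$ for each cell meeting $3B$;*
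- *a random vector $\gamma\in\Gamma$, of length uniformly $o(R)$;*
- *a symmetric reflexive relation, "linked", on the cells meeting $2B$.*

*They have the following properties.*

(a) *Each $P_\lambda$ is separated, has density $1-o(1)$, and keeps distance at least 1 from the boundaries of the cells.*

(b) *In $B$, the set $P$ and the patchwork $\bigcup_Q(P_{\lambda(Q)}\cap Q)$ differ by at most $(C\kappa+o(1))R^2$ points.*

(c) *Let $\nu=\sum_\lambda p_\lambda\sum_{y\in P_\lambda}\delta_y$. The pairs $y,y'\in2B$ with $|y-y'|<\sqrt r$ have $\nu\times\nu$ measure at most $(C\kappa^{1/4}+o(1))R^2$.*

(d) *The cells linked to any given cell have total area $o(R^2)$, uniformly.*

(e) *For each $k$, uniformly over pairwise unlinked cells $Q_1,\dots,Q_k$,*
$$\mathbb P\big(\lambda(Q_j+\gamma)=\lambda_j\text{ for all }j\big)=\prod_jp_{\lambda_j}+o(1).$$

*Proof.* Put $n=\lfloor2\log_5R\rfloor$ and $M=\lfloor\kappa n\rfloor$. The tiles meeting $4B$ descend from one triangle. In auxiliary coordinates centered at a vertex of that triangle, its descendants of level $l$ have grids $5^{l/2}e^{i\alpha X}\mathbb Z[i]$.

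The sides of a triangle of index $X$ have directions $\alpha X$ or $\alpha(X\pm1)$ modulo $\pi/2$. So triangles sharing a boundary segment have indices differing by at most 2. It follows that the index at level $l$ varies by $O(1)$ over a convex set of diameter $O(5^{l/2})$. We rotate the auxiliary coordinates so that the index at level $n$ is $O(1)$ on $4B$, and the index $X(z)$ at level $M$ is even. By (3), $X(z)^2$ has mean at most $Cn$ over $4B$.

Let $\delta$ be given by Theorem 2 for $\eta=\kappa$. Cut $[-1/\kappa,1/\kappa]$ into finitely many intervals of length at most $\min(\kappa,\delta\sqrt\kappa/2)$. The labels are these intervals and the two remaining half-lines. Let $p_\lambda$ be the mass of $\lambda$ under the centered normal law of variance $2(1-\kappa)/3$.

For each label choose an even integer $X_\lambda$ within 1 of $\sqrt n$ times one of its finite endpoints, and a brick tiling with grid $5^{M/2}e^{i\alpha X_\lambda}\mathbb Z[i]$. All these tilings are invariant under
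$$\Gamma=2\cdot5^{M/2+H}\mathbb Z[i],\qquad H=\lceil\sqrt n/\kappa\rceil.$$
Subdivide each of them $M$ times, take the marked points, and delete those within distance 1 of a cell boundary. This defines $P_\lambda$, and (a) holds.

Let $\lambda(Q)$ be the label containing the mean of $X(z)/\sqrt n$ over $Q$. A cell is comparable to a triangle only $O(H)$ levels above level $M$. So by (3),
$$X(z)\text{ has variance }O(H)=o(n)\text{ on each cell.}\tag9$$

To prove (b), note that by Chebyshev's inequality the cells labeled by half-lines have area at most $C\kappa^2R^2$. On any other cell, by (9), $|X-X_{\lambda(Q)}|$ has mean at most $\delta\sqrt M$ for small $r$. By Theorem 2, rescaled and with $N=M$, the pinwheel tiling and the subdivided brick tiling agree on all but a proportion $\kappa$ of that cell. Tiles have area 1, and only $o(R^2)$ of them are near cell boundaries, so (b) follows.

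For (c), the pairs of labels with $|X_\lambda-X_{\lambda'}|\le3\kappa^{1/4}\sqrt n$ have probability at most $C\kappa^{1/4}$. The points of $P_\lambda$ whose tiles have index farther than $\kappa^{1/4}\sqrt n$ from $X_\lambda$ have density at most $C\kappa^{1/2}$. Since the sets are separated, both classes may be discarded.

The remaining pairs come from tiles whose grids $G,G'$ satisfy $G'=\rho^{\pm D}G$ with $D\ge\kappa^{1/4}\sqrt n/2$. There are $O(n^2)$ such pairs of grids, and the marked points of tiles with a given grid lie in eight of its cosets. Modulo $G'$, a coset of $G$ is equidistributed over a coset of $G+G'$. By (5), the proportion of its points within $\sqrt r$ of a given coset of $G'$ is at most $C(r+5^{-D})=o(n^{-2})$. This proves (c).

Now put $n_0=n-\lceil n^{1/4}\rceil$ and $N=n_0-M$. Write each cell as $z_Q+Q_0$, where $Q_0$ is a fundamental square of $\Gamma$ with a corner at 0. Let $U$ be a square with a corner at 0, made of $\Gamma$-translates of $Q_0$, with side between $5^{n_0/2}$ and twice that. Take $z$ uniform in $U$, and define $\gamma$ by $z\in\gamma+Q_0$.

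For two cells $Q,Q'$, form the quantity $c^{ij}$ of Lemma 2 from the hands seen at $z_Q+z$ and $z_{Q'}+z$ in descending from level $n_0$ to level $M$. Denote it by $c(Q,Q')$. Call the cells linked if $\mathbb Ec(Q,Q')>n^{-1/4}$. Every cell is linked to itself.

Fix $Q$ and $z$, and choose $Q'$ uniformly among the cells meeting $2B$. A triangle comparable to a cell contains a bounded number of the points $z_{Q'}+z$. So, apart from the last $O(H)$ terms, the hands at $z_{Q'}+z$ have law at most $C$ times that of the Markov chain. For that chain $\mathbb E(\sum_{t<N}e_t\epsilon_t)^2\le CN$ whenever $|e_t|\le1$, as its correlations are summable. The average of $c(Q,Q')$ over $Q'$ is therefore $O(n^{-1/2}+H/n)$. Averaging over $z$ and using Markov's inequality gives (d).

Finally, for pairwise unlinked cells, apply Lemma 2 on $U$, rescaled, to the translates by $-z_{Q_j}$ of the tiling of level $n_0$. The indices at that level are $O(n^{1/4})$. So the variables $X(z_{Q_j}+z)/\sqrt n$ converge to independent centered normal variables of variance $2(1-\kappa)/3$. The convergence is uniform, because it holds along every sequence of such cells. Given $\gamma$, the point $z_{Q_j}+z$ is uniform in $Q_j+\gamma$. By (9), the means over these cells have the same limit, which is (e). ∎

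We also need some estimates valid for any scatterers. An oriented line with direction $v=e^{i\theta}$ has the form $\{x:\langle x,iv\rangle=s\}$. We measure sets of lines by $d\theta\,ds$, and consider only lines meeting $B$. The lines within $r$ of both $y$ and $y'$ have measure at most
$$C\min\big(r,\ r^2/|y-y'|\big).\tag{10}$$

**Lemma 6.** *Follow the particle up to time $t_0R$ among disks with any separated set of centers.*

(a) *The expected number of collisions is at most $C$. For a finite set $Y$, the expected number of its points within $3r$ of the path is at most $C|Y|/R^2$.*

(b) *For a set $\mathcal L$ of lines, the probability that some flight begins along a line in $\mathcal L$ is at most $C(|\mathcal L|/R)^{1/2}$.*

(c) *Fix points $q=y_0,y_1,\dots,y_j,y$ with $|y-y_j|\ge1$. Consider the initial directions at $q$ for which, other disks being ignored, the particle is reflected successively by the disks at $y_1,\dots,y_j$ and then passes within $r$ of $y$. They have measure at most*
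$$C_j\,\frac r{|y-y_j|}\prod_{i=1}^j\min\Big(1,\frac r{|y_i-y_{i-1}|}\Big).$$

*Proof.* Liouville measure is invariant, and its flux through a curve is $d\theta\,ds$ [5, Chapter 2]. The initial density is at most $CR^{-2}$. So the expected number of crossings of a circle along a given set of lines is at most $C/R$ times the measure of that set. Applying this to circles of radii $r$ and $3r$ gives (a); starts inside these circles contribute less.

For (b), let $h(L)$ be the number of centers in $2B$ within $r$ of $L$. By (10), $\int h^2\le CR$. The expected number of collisions with outgoing line in $\mathcal L$ is at most $(C/R)\int_{\mathcal L}h$, and we apply the Schwarz inequality. The first flight contributes at most $C|\mathcal L|/R$.

For (c), let $\theta_i$ be the direction after the $i$th reflection, and $\phi_i$ the angle of incidence. Let $\varrho_i$ be the radius of curvature, just before that reflection, of the wave front issuing from $q$. The front is dispersing, so $\varrho_i$ is at least the length of the preceding flight. The mirror equation [5, Chapter 3] says that a reflection adds $2/(r\cos\phi_i)$ to the curvature. Hence
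$$\Big|\frac{d\theta_i}{d\theta_{i-1}}\Big|=1+\frac{2\varrho_i}{r\cos\phi_i}\ge\max\Big(1,\frac{|y_i-y_{i-1}|}{2r}\Big).$$
Likewise, the signed distance of $y$ from the last ray has derivative at least $|y-y_j|/2$ in modulus with respect to $\theta_j$. This distance is a semialgebraic function of the initial velocity, of complexity depending only on $j$. Away from tangencies its level sets are discrete, and so have at most $C_j$ points. Changing variables gives (c). ∎

Call the points of $\bigcup_\lambda P_\lambda$ in $2B$ "candidates". For a line $L$, let $\mu_L$ be the image of $\nu$ under
$$y\mapsto\big(r\langle y,v\rangle,\ (\langle y,iv\rangle-s)/r\big).$$
Given small $\eta>0$, call $L$ "regular" if the following hold.

(R1) $\big|\mu_L(I\times J)-|I||J|\big|\le\eta$ for all intervals $I\subset[-\Lambda,\Lambda]$ and $J\subset[-1,1]$.

(R2) No two candidates within $r$ of $L$ belong to the same $P_\lambda$ and the same cell.

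(R3) No two candidates within $r$ of $L$ lie in distinct linked cells.

**Lemma 7.** *The irregular lines have measure at most $(C\eta^{-6}\kappa^{1/4}+o(1))R$.*

*Proof.* Over any separated set of $o(R^2)$ points at distance at least $c_0$ from $y$, one has $\sum|y-y'|^{-1}=o(R)$. With (10) and Lemma 5(d), this shows that (R2) and (R3) fail on sets of measure $o(R)$.

For (R1), fix $I$ and $J$, and compute two moments of $\mu_L(I\times J)$ for a uniformly chosen line. If $\nu$ were Lebesgue measure, this variable would be identically $|I||J|$. By Lemma 5(a), the measure $A\mapsto r^2\nu(RA)$ converges to Lebesgue measure. So the first moment tends to $|I||J|$.

The second moment is $(4\pi\Lambda R)^{-1}\iint k_r\,d\nu\,d\nu$, where $k_r(y,y')$ is the measure of the lines that map both points into $I\times J$. For distant points we may use their two transverse coordinates as coordinates on these lines, with Jacobian asymptotic to $r^2/|y-y'|$. Thus
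$$r^{-3}k_r(Rx,Rx')\longrightarrow|J|^2\,\chi(x,x')/|x-x'|,$$
locally uniformly off a closed null set. Here $\chi$ counts the orientations of the line through $x$ and $x'$ for which both abscissae are in $I$ and the offset is in $[-\Lambda,\Lambda]$.

By (10), the pairs with $\sqrt r\le|y-y'|\le\varepsilon R$ contribute at most $C\varepsilon+o(1)$. So the pairs at distance at least $\sqrt r$ contribute in the limit what they do for Lebesgue measure, namely $|I|^2|J|^2$. The closer pairs contribute at most $C\kappa^{1/4}+o(1)$, by (10) and Lemma 5(c).

The variance is therefore at most $C\kappa^{1/4}+o(1)$. Apply Chebyshev's inequality to the $O(\eta^{-4})$ rectangles with corners on a grid whose mesh is a small multiple of $\eta$. Monotonicity extends the estimate to all rectangles. ∎

*Proof of Theorem 1.* Let $A$ be the event that $(\xi_j,b_j)\in I_j\times J_j$ for all $j\le k$, where the $I_j$ and $J_j$ are bounded intervals, and take $t_0>\sum\sup I_j$. We show that
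$$\mathbb P(A)\to\prod_{j=1}^k\int_{I_j\times J_j}e^{-2\xi}\,d\xi\,db.\tag{11}$$
Since $f_0$ is arbitrary, this also gives asymptotic independence from $(rq,v)$. Constants may now depend on $k$. Write $\mathcal E$ for any quantity bounded by $C\eta+C\eta^{-3}\kappa^{1/8}+o(1)$.

We first study the patchwork in which the cells receive independent labels with law $(p_\lambda)$. Denote probability in this model by $\mathbb P^*$. Say that a cell is "inspected" once the path has come within $r$ of one of its candidates. For fixed $(q,v)$, changing the labels of uninspected cells does not change the path so far.

We claim that for some $K=K(\kappa,\eta)$ the following hold up to time $t_0R$, outside an event of $\mathbb P^*$-probability $\mathcal E$.

(E1) There are at most $K$ collisions, at most $K$ candidates lie within $3r$ of the path, and none lies within $r$ of $q$.

(E2) Every flight begins along a regular line.

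(E3) After a collision with the disk at $y_j$, each candidate within $r$ of the outgoing half-line lies either in the cell of $y_j$, or in a cell linked to no cell inspected so far.

Every patchwork is separated, so (E1) follows from Lemma 6(a), and (E2) from Lemmas 6(b) and 7.

Suppose that (E1) holds and (E3) fails. Then at most $K$ candidates lie within $2r$ of the polygon $q,y_1,\dots,y_j$, and their cells include all those inspected so far. Fix $q$ and a polygon with this property. By Lemma 5(d) there are $o(R^2)$ possibilities for the offending candidate $y$. Each is at distance at least 2 from $y_j$, so $\sum_yr/|y-y_j|=o(1)$. Moreover, for every $x$, the sum of $\min(1,r/|y'-x|)$ over all candidates $y'$ is bounded independently of $r$. Summing the bound of Lemma 6(c) over $y$, over the polygons and over $j\le K$ therefore gives $o(1)$. This proves the claim.

Now condition on $(q,v)$ and on the labels inspected up to the $j$th collision, where $j=0$ means the start. The other labels remain independent. Except with probability $\mathcal E$, the outgoing line $L$ is regular, and every cell with a candidate within $r$ of the outgoing half-line is uninspected, apart from the cell of $y_j$. By (R2) that cell causes no collision on this flight, and each other cell supplies at most one disk meeting $L$.

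Measure abscissae from the start of the flight, and let $\mu_Q$ be the part of $\mu_L$ on $(0,\sup I_{j+1}]\times[-1,1]$ that comes from the cell $Q$. Cells have diameter $o(R)$, so (R1) bounds the mass of each $\mu_Q$ by $2\eta$. The conditional probability that the next center has coordinates in $I_{j+1}\times J_{j+1}$ is
$$\sum_Q\int_{I_{j+1}\times J_{j+1}}\ \prod_{Q'\ne Q}\Big(1-\mu_{Q'}\big((0,\xi)\times[-1,1]\big)\Big)\,d\mu_Q(\xi,b),$$
where the cell of $y_j$ is omitted. By (R1) the product is $e^{-2\xi}+O(\eta)$. By (R1) again and integration by parts, the whole expression is
$$\int_{I_{j+1}\times J_{j+1}}e^{-2\xi}\,d\xi\,db+O(\eta).$$
The abscissa of the center differs from $\xi_{j+1}$ by at most $r^2$, which (R1) also absorbs. By induction on $j$, $\mathbb P^*(A)$ is within $\mathcal E$ of the right side of (11).

Next give each cell $Q$ the label $\lambda(Q+\gamma)$, with $\gamma$ independent of $(q,v)$. Denote probability in this model by $\mathbb P'$. For fixed $(q,v)$, record the cells inspected up to time $t_0R$ together with their labels. These records partition the labelings into cylinder sets, on each of which the path is constant.

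If (E1)–(E3) hold, the record involves at most $K$ cells, and they are pairwise unlinked. Indeed, (R3) applies to cells first inspected on the same flight, and (E3) to all other pairs. Such a cylinder has $\mathbb P^*$-probability at least $(\min p_\lambda)^K$. So by Lemma 5(e) its $\mathbb P'$-probability is at least $1-o(1)$ times as large, uniformly. Summing over cylinders and integrating over $(q,v)$ gives $\mathbb P'(A)\ge\mathbb P^*(A)-\mathcal E$. The same holds for the complement of $A$, so $|\mathbb P'(A)-\mathbb P^*(A)|\le\mathcal E$.

The sets $P_\lambda$ are $\Gamma$-periodic. Hence $\mathbb P'(A)$ is the probability of $A$ for a particle started at $q+\gamma$ in the fixed patchwork of Lemma 5(b). Since $|\gamma|=o(R)$, starting at $q$ instead changes it by $o(1)$. The paths in this patchwork and in $P$ agree unless they come within $r$ of a point where the two sets differ. By Lemmas 5(b) and 6(a), that has probability at most $C\kappa+o(1)$. So the two sides of (11) differ by $\mathcal E$. Let $r\to0$, then $\kappa\to0$, then $\eta\to0$.

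Finally, a collision with parameter $b$ replaces $v$ by $-ve^{2i\arcsin b}$. The rescaled position and velocity at time $t$ are thus an almost everywhere continuous function of the initial data and the $(\xi_j,b_j)$. Their limit is the random flight process with collision rate 2 and uniform impact parameters, whose forward equation is (1). ∎

Theorem 1 should be compared with the result of Marklof and Strömbergsson [14] on unions of finitely many lattices, where the tail of the free path law becomes lighter as lattices are added. A particle in a pinwheel tiling sees a number of lattices which grows without bound as $r\to0$, though only like $\sqrt{\log(1/r)}$. We therefore expect the convergence to be very slow, and we have not proved a rate.

The proof uses more about the pinwheel than the hypotheses of Radin's unique ergodicity theorem [16]: it needs the nested Gaussian grids and the coincidences of Lemma 4. We do not know whether every inflation rule satisfying those hypotheses leads to Lorentz's equation.
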